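\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Anosov diffeomorphisms with non-ergodic invariant densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $C^1$ Anosov diffeomorphisms of the two-torus, arbitrarily close to the cat map, which preserve a probability measure with a bounded and almost everywhere positive density, and which are not ergodic. This settles the non-singular version of a question of Bowen. The same construction realizes non-singular Bernoulli shifts, among them shifts with weakly mixing Maharam extensions, as horseshoes of positive area in conservative Anosov diffeomorphisms.
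\end{abstract}

\maketitle

\section{Introduction and the statements of the main results}

\subsection{Conservative Anosov diffeomorphisms}

A $C^1$ diffeomorphism $f$ of $\bT^2$ preserves the class of the Lebesgue measure $\Leb$. We call $f$ \emph{conservative} if no set of positive area has pairwise disjoint iterates, and \emph{ergodic} if every invariant Borel set is null or conull. Note that conservativity is weaker than preservation of area.

For Anosov diffeomorphisms of class $C^2$, conservativity implies ergodicity. Indeed, a conservative one has a positive continuous invariant density \cite{GO73,LS72}, and then Anosov's theorem \cite{A67} applies. These results rest on the absolute continuity of the invariant foliations, which can fail in class $C^1$. Bowen asked whether an area-preserving $C^1$ Anosov diffeomorphism must nevertheless be ergodic. In non-singular ergodic theory the question takes the following form.
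\begin{center}
\textit{Is every conservative $C^1$ Anosov diffeomorphism ergodic? Is this true at least when it preserves a probability measure equivalent to area?}
\end{center}

Several pathologies in class $C^1$ are known. Bowen \cite{B75} constructed a horseshoe of positive area, and Robinson and Young \cite{RY80} placed such a horseshoe in an Anosov diffeomorphism whose foliations are not absolutely continuous. A horseshoe of positive area does not by itself answer the question: in Bowen's model, the points which approach it from outside also have positive area, and they never return. Quas \cite{Q96} found a non-ergodic $C^1$ expanding map of the circle which preserves length, but its natural extension is not a diffeomorphism. Kosloff \cite{K21} constructed conservative $C^1$ Anosov diffeomorphisms of type $III_1$, and these are ergodic.

\subsection{Non-singular Bernoulli shifts}

The symbolic models for this problem are the shift on $\{1,\ldots,k\}^{\bZ}$ with a non-stationary product measure $\mu=\prod_n\mu_n$, and its Markov analogues. For these, the evidence points towards a positive answer. Kosloff \cite{K18} proved that conservative Bernoulli and Markov shifts with non-degenerate marginals are ergodic, and pointed out that this obstructs a natural approach to a variant of Bowen's question. Danilenko \cite{D18} extended the Bernoulli case to amenable groups. Bj\"orklund and Kosloff then went beyond ergodicity. For the integers, their theorem reads as follows.

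\begin{theorem}\cite[Theorem 1.2]{BK18}
\label{BKthm}
Let $k=2$, and suppose that the shift is non-singular and conservative for $\mu$. If the numbers $\mu_n(1)$ stay away from $0$ and $1$, converge to a limit $p$ as $|n|\to\infty$, and satisfy $\sum_n(\mu_n(1)-p)^2=\infty$, then the Maharam extension of the shift is weakly mixing.
\end{theorem}

Ergodicity and type were subsequently studied for arbitrary marginals on two symbols in \cite{BKV21}. All of these proofs are forms of Hopf's argument. They compare the Radon--Nikodym cocycle along homoclinic orbits, and thereby use that $\mu$ has a product structure. In our examples this structure is present on a horseshoe, but it is absent between the horseshoe and its complement.

\subsection{Main results}

The answer to both questions above is negative.

\begin{theorem}
\label{main}
Let $A_0$ be a hyperbolic automorphism of $\bT^2$ with positive eigenvalues. Every $C^1$ neighbourhood of $A_0$ contains an Anosov diffeomorphism $f$ such that
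\begin{itemize}
\item $f$ preserves a probability measure whose density with respect to $\Leb$ is bounded and almost everywhere positive, and
\item $f$ has a totally disconnected compact invariant set of positive area.
\end{itemize}
In particular, $f$ is conservative and not ergodic.
\end{theorem}

\begin{remark}
In class $C^2$, the first property is equivalent to the existence of a positive continuous invariant density. In our examples we obtain neither continuity nor a positive lower bound for the density. Bowen's original question, in which the invariant measure is $\Leb$ itself, is therefore not answered here.
\end{remark}

The dynamics on the invariant set can be prescribed. By a \emph{horseshoe} we mean a locally maximal compact invariant set on which the map is topologically conjugate to a full shift.

\begin{theorem}
\label{main2}
Let $k\ge2$, and let $(\mu_n)_{n\in\bZ}$ be strictly positive probability vectors on $\{1,\ldots,k\}$ such that
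\begin{equation}
\label{BV}
\lim_{|n|\to\infty}\mu_n=\Big(\frac1k,\ldots,\frac1k\Big)\quad\text{and}\quad\sum_{n\in\bZ}\|\mu_{n+1}-\mu_n\|<\infty .
\end{equation}
Then there is a $C^1$ Anosov diffeomorphism $F$ of $\bT^2$ with a horseshoe $\Lambda$ such that
\begin{itemize}
\item the conjugacy from the shift to $F|_\Lambda$ sends $\mu$ to a measure equivalent to $\Leb|_\Lambda$, and
\item $F$ preserves a finite measure equivalent to $\Leb|_{\bT^2\setminus\Lambda}$.
\end{itemize}
\end{theorem}

\begin{corollary}
There is a conservative $C^1$ Anosov diffeomorphism of $\bT^2$ with two complementary invariant sets of positive area, such that the first carries a finite invariant measure equivalent to area, while on the second the Maharam extension is weakly mixing.
\end{corollary}

\begin{proof}
Let $k=2$ and $\mu_n(1)=\frac12+a_n$, where $a_n=(n\log n)^{-1/2}$ for $n\ge10$ and $a_n=0$ otherwise. Then \eqref{BV} holds and $\sum_n a_n^2=\infty$. Moreover, $\sum_h(a_{h+n}-a_h)^2=O(\log\log|n|)$, so that
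\[
\sum_n\exp\Big(-\kappa\sum_h(a_{h+n}-a_h)^2\Big)=\infty\quad\text{for all $\kappa>0$}.
\]
By \cite[Proposition 4.1]{VW18}, this condition implies that the shift is conservative. Now apply Theorems \ref{BKthm} and \ref{main2}.
\end{proof}

\subsection{A few words about the proofs}

Let $A$ be an automorphism with eigenvalues $\lambda>1$ and $1/\lambda$. We use linear coordinates $(x,y)$ along the expanding and the contracting direction, with area element $dx\,dy$. A \emph{linear horseshoe} with $k\ge2$ strips consists of
\begin{itemize}
\item an embedded closed rectangle $R=I\times J$,
\item disjoint closed intervals $I_1,\ldots,I_k$ in the interior of $I$, and disjoint closed intervals $J_1,\ldots,J_k$ in the interior of $J$,
\item increasing affine bijections $T_a:I_a\to I$ and $S_a:J\to J_a$,
\end{itemize}
such that $A(x,y)=(T_ax,S_ay)$ on $I_a\times J$. We write
\[
D=\bigcup_a I_a\times J,\qquad D'=A(D)=\bigcup_a I\times J_a,\qquad q=\frac{k}{\lambda}<1 .
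\]
Linear horseshoes with any number of strips exist by Lemma \ref{horseshoe} in the appendix, since strips may be discarded. Both theorems will be deduced from the following statement.

\begin{proposition}
\label{prop}
Fix a linear horseshoe with $k$ strips, a sequence $(\mu_n)$ as in Theorem \ref{main2}, and $\eps>0$. There is a $C^1$ diffeomorphism $F$ of $\bT^2$ with the following properties.
\begin{enumerate}
\item $F=A$ outside a compact subset of the interior of $D$, and $F(I_a\times J)=I\times J_a$. At every point, $DF$ is within $\eps$ of a matrix $\diag(\alpha,1/\beta)$ with $\alpha,\beta\in[3k/4,3\lambda]$.
\item The set $\Lambda=\bigcap_nF^n(D)$ is a horseshoe, and the conjugacy sends $\mu$ to a measure equivalent to $\Leb|_\Lambda$.
\item $F$ preserves a finite measure $\sigma$ which is equivalent to $\Leb|_{\bT^2\setminus\Lambda}$ and equal to $\Leb$ outside $D\cap D'$.
\item If all $\mu_n$ are uniform, then $\Leb|_\Lambda$ is invariant and $\sigma$ has a bounded density.
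\end{enumerate}
\end{proposition}

Since $3k/4\ge 3/2$, property (1) with small $\eps$ shows that the constant cones around the two axes are strictly invariant and expanded, under $F$ and $F^{-1}$ respectively. Hence $F$ is Anosov, and Theorem \ref{main2} follows. Theorem \ref{main} is deduced in Section \ref{sec:close}.

On $D$ we shall set $F=\Phi A\Phi^{-1}$, where $\Phi$ is an explicit homeomorphism of $R$. On every horizontal line, the first coordinate of $\Phi$ is the distribution function of a measure. On the lines which meet the horseshoe, this measure charges the Cantor set, as in \cite{B75}. On all other lines it does not. The idea of letting the size of the Cantor set depend on the leaf goes back to \cite{RY80}. The new point is that the two coordinates of $\Phi$ can be balanced so that the Jacobian of $F$ along every complete passage through $D$ equals exactly one, while $DF$ remains continuous at the horseshoe.

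\section{Proof of Proposition \ref{prop}}

\subsection{Notation}

\subsubsection{Partitions of unity}

For a word $u=u_1\ldots u_m$, put $T_u=T_{u_m}\cdots T_{u_1}$ and $I_u=T_u^{-1}(I)$, with $I_\emptyset=I$. Let $K^+=\bigcap_m\bigcup_{|u|=m}I_u$. We say that $x$ has \emph{depth} $m$ if $x\in I_u\setminus\bigcup_aI_{ua}$ for some $u$ of length $m$.

Fix a smooth $\varphi:I\to[0,1]$ which is supported in the interior of $I$ and equals $1$ near $\bigcup_aI_a$. Let $\varphi_u$ be $\varphi\circ T_u$ on $I_u$ and $0$ elsewhere, and set
\[
\psi_u=\varphi_u-\sum_a\varphi_{ua},\qquad \psi_m=\sum_{|u|=m}\psi_u\quad(m\ge0),\qquad\psi_{-1}=1-\varphi .
\]
These functions are non-negative, and $\sum_{m\ge-1}\psi_m=1$ on $I\setminus K^+$. At a point of depth $m$, only $\psi_{m-1}$ and $\psi_m$ can be non-zero. Furthermore, $\int\psi_u=(1-q)\lambda^{-|u|}\int\varphi$, and
\begin{equation}
\label{equiv}
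\psi_{au}=\psi_u\circ T_a,\qquad\psi_\emptyset=\psi_{-1}\circ T_a,\qquad\psi_{-1}=0\qquad\text{on $I_a$}.
\end{equation}
With the maps $S_a^{-1}$ in place of $T_a$, we obtain in the same way intervals $J_v$, a Cantor set $K^-\subset J$ and functions $\chi_i$, $i\ge-1$. They satisfy $\chi_{i+1}\circ S_a=\chi_i$ and $\chi_{-1}\circ S_a=0$.

\subsubsection{Stopping rules}

Fix an integer $B$ with $(2/3)^B\lambda\le1/2$. Let $N\ge B$ be a large integer, and put $n_i=2N+Bi$. We take $N$ so large that
\begin{equation}
\label{Nlarge}
\tfrac34\le k\mu_j(a)\le\tfrac43\quad\text{and}\quad\Big(1-\frac3{2N}\Big)k\mu_j(a)\ge q\qquad\text{for all $|j|\ge2N$},
\end{equation}
that also $1-3/(2N)\ge q$, and that there is a non-increasing sequence $\gamma_0,\ldots,\gamma_{2N}$ with
\[
\gamma_0=\cdots=\gamma_N=1-q,\qquad\gamma_{m-1}\le2\gamma_m,\qquad\gamma_{2N}=3/(2N)^2 .
\]
For $i\in\{0,1,\ldots,\infty\}$, set $\gamma(i,m)=\gamma_m$ if $m\le 2N$, and
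\[
\gamma(i,m)=3m^{\vartheta(i,m)-2},\quad\text{where }\vartheta(i,m)=\min\big\{1,(m/n_i-1)^+\big\},\quad\text{if $m\ge2N$}.
\]
Thus $\gamma(i,m)=3/m^2$ for $2N\le m\le n_i$, and $\gamma(i,m)=3/m$ for $m\ge2n_i$. Let $p_{i,j}=\mu_j$ if $2N<j\le n_i$, and let $p_{i,j}$ be uniform for all other $j\ge1$. Finally, for $i=-1$ we set $\gamma(-1,0)=1-q$ and $\gamma(-1,m)=\gamma(0,m-1)$, and let all $p_{-1,j}$ be uniform. We use the convention $\infty+1=\infty$.

\subsubsection{The map $\Phi$}

Given $i$, choose a random point of $I$ as follows. Start from the empty word. At a word of length $m$, stop with probability $\gamma(i,m)$, and otherwise append a letter with law $p_{i,m+1}$. If the process stops at $u$, choose a point with density proportional to $\psi_u$. If it never stops, take the point of $K^+$ coded by the resulting infinite word. Let $\eta_i$ be $\int\varphi$ times the law of this point, plus $\psi_{-1}\,dx$.

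The total mass of $\eta_i$ is $|I|$. Outside $K^+$, its density is $\psi_{-1}+\sum_uc(i,u)\psi_u$, where for $|u|=m$,
\begin{equation}
\label{defc}
c(i,u)=\frac{\gamma(i,m)}{1-q}\ \prod_{j=0}^{m-1}\frac{1-\gamma(i,j)}{q}\ \prod_{j=1}^mk\,p_{i,j}(u_j).
\end{equation}
Note that constant stopping probabilities $1-q$ and uniform letters would produce the Lebesgue measure on $I$. Note also that $c(i,u)=c(\infty,u)$ if $i\ge0$ and $|u|\le n_i$.

Let $X_i(x)=\min I+\eta_i([\min I,x])$. Define $Y_m:J\to J$ in the same way, with the same numbers $\gamma$ and with $\mu_{1-j}$ in place of $\mu_j$. We set $\Phi=(X,Y)$, where
\[
X(x,y)=\sum_{i\ge-1}\chi_i(y)X_i(x),\qquad Y(x,y)=\sum_{m\ge-1}\psi_m(x)Y_m(y).
\]
The first formula is used for $y\notin K^-$, and $X(x,y)=X_\infty(x)$ for $y\in K^-$. Likewise, $Y(x,y)=Y_\infty(y)$ for $x\in K^+$. The construction is symmetric under exchanging $x$ with $y$ and $A$ with $A^{-1}$.

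\subsection{Three lemmas}

Throughout, $N$ is assumed to be sufficiently large. The first lemma concerns one variable, and it applies equally to the maps $Y_m$.

\begin{lemma}
\label{lem1}
\leavevmode
\begin{enumerate}
\item[(a)] Each $X_i$ is an increasing homeomorphism of $I$, equal to the identity outside $\bigcup_{|u|=N}I_u$. We have $c(i,u)\ge\frac12(|u|+1)^{-2}$, and
\[
\sup|X_{i'}-X_i|\le|I|\,(2/3)^{N+Bi}\qquad\text{for $i'>i$}.
\]
\item[(b)] For finite $i$, we have $\eta_i(K^+)=0$, and $\eta_{i+1}$ has a positive continuous density with respect to $\eta_i$. The restriction of $\eta_\infty$ to $K^+$ is a positive multiple of $\prod_jp_{\infty,j}$.
\item[(c)] There are continuous functions $E_i:\bigcup_aI_a\to[3k/4,3\lambda]$ such that
\[
d(X_{i+1}\circ T_a)=E_i\,dX_i\quad\text{as measures on $I_a$}.
\]
Moreover, $E_{-1}=\lambda$, and $E_i\to E_\infty$ uniformly.
\end{enumerate}
\end{lemma}

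The second lemma says that the conjugated map is of class $C^1$, although $\Phi$ is singular.

\begin{lemma}
\label{lem2}
The map $\Phi$ is a homeomorphism of $R$ which maps each of the strips $I_a\times J$ and $I\times J_a$ onto itself. Define $F=\Phi A\Phi^{-1}$ on $D$ and $F=A$ elsewhere. Then $F$ is a $C^1$ diffeomorphism which satisfies property {\rm(1)} of Proposition \ref{prop}. Outside
\[
L=(K^+\times J)\cup(I\times K^-),
\]
the map $\Phi$ is smooth, with Jacobian at least $\frac12\,\partial_xX\,\partial_yY$.
\end{lemma}

The third lemma provides the invariant density.

\begin{lemma}
\label{lem3}
There is a positive integrable function $\Theta$ on $R\setminus L$ such that $\Theta\circ A=\Theta$ on $D\setminus L$, and
\[
\Theta=\partial_xX\ \text{ outside }D',\qquad\Theta=\partial_yY\ \text{ outside }D .
\]
If all $\mu_n$ are uniform, then $\Theta/(\partial_xX\,\partial_yY)$ is bounded.
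\end{lemma}

\subsection{Proof of Proposition \ref{prop} assuming Lemmas \ref{lem1}, \ref{lem2} and \ref{lem3}}

Property (1) is part of Lemma \ref{lem2}.

We have $\Lambda=\Phi(K^+\times K^-)$. Code a point $(x,y)\in K^+\times K^-$ by the sequence $\omega$ for which $x\in\bigcap_mI_{\omega_1\ldots\omega_m}$ and $y\in\bigcap_mJ_{\omega_0\ldots\omega_{-m}}$. Then $A$ becomes the shift. On $K^+\times K^-$, the map $\Phi$ is the product map $(X_\infty,Y_\infty)$. By Lemma \ref{lem1}(b), the measure $\Leb|_\Lambda$ therefore corresponds to a positive multiple of a product measure, whose $n$-th marginal is $\mu_n$ for all but finitely many $n$ and is uniform otherwise. This proves (2) and the first half of (4).

Next we show that $\Phi(L)\setminus\Lambda$ is a null set. If $y\notin\bigcup_aJ_a$, then $Y(x,y)=y$, and $X(\cdot,y)$ is a convex combination of $X_{-1}$ and $X_0$. So $X(\cdot,y)$ is absolutely continuous. By Fubini's theorem,
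\[
Z=\Phi\Big(K^+\times\Big(J\setminus\bigcup_aJ_a\Big)\Big)
\]
is null. If $x\in K^+$ and $y$ has depth $\ell$, then $\Phi(x,y)\in F^\ell(Z)$. Since $F$ is of class $C^1$, the set $\Phi(K^+\times(J\setminus K^-))$ is null. The same holds for $\Phi((I\setminus K^+)\times K^-)$, by symmetry.

Let $\sigma=\Phi_*(\Theta\Leb)$ on $R$ and $\sigma=\Leb$ outside $R$. The set $L$ is null, and $\Phi$ is a diffeomorphism from $R\setminus L$ onto its image. Hence $\sigma$ is a finite measure equivalent to $\Leb|_{\bT^2\setminus\Lambda}$.

The set $R\setminus D'$ is preserved by $\Phi$. On it, $\Phi(x,y)=(X(x,y),y)$, where $X(\cdot,y)$ is absolutely continuous with derivative $\Theta$. Therefore $\sigma=\Leb$ outside $D'$. By symmetry, $\sigma=\Leb$ outside $D$.

It follows that $F$, which equals $A$ outside $D$, sends $\sigma|_{\bT^2\setminus D}$ to $\sigma|_{\bT^2\setminus D'}$. Since $\Theta\circ A=\Theta$ on $D$, it also sends $\sigma|_D$ to $\sigma|_{D'}$. This proves (3).

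Finally, the density of $\sigma$ at $\Phi(z)$ is at most $2\Theta/(\partial_xX\,\partial_yY)$ evaluated at $z$. This gives the second half of (4). \qed

\section{Proof of Lemma \ref{lem1}}

\subsection{Parts (a) and (b)}

By \eqref{Nlarge}, every letter has probability at most $2/3$. So $\eta_i$ has no atoms. Its density is positive on the dense set $I\setminus K^+$, and thus $X_i$ is a homeomorphism.

Suppose that two of our random procedures follow the same rules until they reach words of length $n$. Then the difference of the resulting measures is a sum, over $|u|=n$, of differences of two measures on $I_u$ with the same mass. This mass is at most $|I|(2/3)^n$. Hence the distribution functions agree outside $\bigcup_{|u|=n}I_u$, and differ by at most $|I|(2/3)^n$ everywhere. We apply this with $n=N$ to compare any $\eta_i$ with the Lebesgue measure, and to compare $\eta_{-1}$ with any $\eta_{i'}$. We apply it with $n=n_i$ to compare $\eta_i$ with $\eta_{i'}$ for $i'>i\ge0$. This proves the claims about $X_i$ in (a).

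The number $c(0,u)$ depends only on $m=|u|$. We denote it by $\Omega(m)$, and set $\Omega(m)=1$ for $m<0$. By \eqref{defc},
\begin{equation}
\label{Omega}
c(0,u)=\Omega(|u|)\quad\text{and}\quad c(-1,u)=\Omega(|u|-1).
\end{equation}
It thus suffices to prove the lower bound on $c(i,u)$ for $i\ge0$.
\begin{itemize}
\item If $m\le N$, then $c(i,u)=1$.
\item If $N<m\le2N$, then $c(i,u)\ge\gamma_{2N}\ge3/(4m^2)$.
\item If $m>2N$, we pair the two factors with index $j$ in \eqref{defc}, for $2N<j<m$. Each pair is at least $1$ by the choice of $N$, and so $c(i,u)\ge\frac34\cdot3m^{-2}$.
\end{itemize}

The probability of never stopping is $\prod_m(1-\gamma(i,m))$. It vanishes for finite $i$ and is positive for $i=\infty$. Conditionally on never stopping, the letters are independent with laws $p_{i,j}$.

For finite $i\ge0$ and $|u|\ge2n_{i+1}$, the ratio $c(i+1,u)/c(i,u)$ depends only on the first $2n_{i+1}$ letters of $u$. For $i=-1$ it equals $\Omega(m)/\Omega(m-1)$, which tends to $1/q$. In both cases, the quotient of the densities of $\eta_{i+1}$ and $\eta_i$ extends to a positive continuous function on $I$. This proves (b).

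\subsection{Part (c)}

For a word $u=au'$, put $E(i,u)=\lambda\,c(i+1,u')/c(i,u)$, and put $E(i,\emptyset)=\lambda$. By \eqref{equiv}, the required identity holds on $I_a\setminus K^+$ with
\begin{equation}
\label{Ei}
E_i=\frac{\sum_uc(i,u)E(i,u)\,\psi_u}{\sum_uc(i,u)\,\psi_u}.
\end{equation}
By \eqref{Omega}, $E_{-1}=\lambda$. From now on let $0\le i\le\infty$. For $m=|u|\ge1$, formula \eqref{defc} gives
\begin{equation}
\label{Eiu}
E(i,u)=\lambda\,\frac{\gamma(i+1,m-1)}{\gamma(i,m)}\ \prod_{j=1}^{m-1}\frac{1-\gamma(i+1,j-1)}{1-\gamma(i,j)}\ \prod_{j=2}^m\frac{p_{i+1,j-1}(u_j)}{p_{i,j}(u_j)} .
\end{equation}
If $m\le2N$, the first product telescopes and the second is trivial. Hence
\[
E(i,u)=\lambda\,\frac{\gamma_{m-1}}{\gamma_m}\,\frac{q}{1-\gamma_{m-1}}\in[k,2\lambda].
\]

We now estimate the factors with $j>2N$. The implied constants depend only on $k$ and $B$. The difference $\vartheta(i+1,j-1)-\vartheta(i,j)$ vanishes unless $n_i<j\le2n_{i+1}+1$. In that range its modulus is at most
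\[
\frac1{n_{i+1}}+\frac{Bj}{n_in_{i+1}}=O(1/j).
\]
Since $\gamma(i,j)\le3/j$, we obtain
\[
\frac{\gamma(i+1,j-1)}{\gamma(i,j)}=1+O\Big(\frac{\log j}{j}\Big)\quad\text{and}\quad\frac{1-\gamma(i+1,j-1)}{1-\gamma(i,j)}=1+O\Big(\frac{\log j}{j^2}\Big).
\]

Let $V(n)=\sum_{l\ge n}\|\mu_{l+1}-\mu_l\|$. By \eqref{BV}, $V(n)$ tends to zero, and it bounds the distance from $\mu_n$ to the uniform vector. The quotient $p_{i+1,j-1}/p_{i,j}$ equals $\mu_{j-1}/\mu_j$ for $2N+1<j\le n_i$, and it equals $1$ for $j>n_{i+1}+1$. For each of the at most $B+2$ other indices $j>2N$, it is $1+O(V(j-1))$.

Put $\delta(n)=(\log n)/n+V(n-1)$. We draw two conclusions from \eqref{Eiu}, both uniform in $i$.
\begin{itemize}
\item If $|u|>2N$, then $E(i,u)=k(1+O(\delta(2N)))$, because the factors with $j\le2N$ in the first product multiply to $q/(1-\gamma_{2N})$.
\item If $n>2N$, and $u,\tilde u$ have length at least $n$ and share their first $n$ letters, then $E(i,u)/E(i,\tilde u)=1+O(\delta(n))$.
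\end{itemize}

By \eqref{Ei}, $E_i(x)$ is a convex combination of two values $E(i,u)$. If $x$ has depth $m$, the words involved are the prefixes of length $m-1$ and $m$ of its itinerary. The first conclusion thus shows that $E_i\in[3k/4,3\lambda]$ for large $N$. The second shows that $E_i$ extends continuously to $K^+$, as the limit of $E(i,u)$ along prefixes.

Suppose that $n_i\ge n>2N$. At points of depth at most $n$ we have $E_i=E_\infty$. At all other points, both functions are within $O(\delta(n))$ of $E(\infty,u)$, where $u$ is the prefix of length $n$. Hence $E_i\to E_\infty$ uniformly.

It remains to check the identity on $K^+$, where only $\eta_\infty$ has mass. For $u=au'$, part (b) gives
\[
\frac{\eta_\infty(K^+\cap I_{u'})}{\eta_\infty(K^+\cap I_u)}=k\prod_{j=2}^m\frac{p_{\infty,j-1}(u_j)}{p_{\infty,j}(u_j)} .
\]
By \eqref{Eiu}, the right-hand side converges to $E_\infty$ uniformly as $m\to\infty$. So $E_\infty$ is the Radon--Nikodym derivative on $K^+$ as well. \qed

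\section{Proofs of Lemmas \ref{lem2} and \ref{lem3}}

\subsection{Proof of Lemma \ref{lem2}}

By Lemma \ref{lem1}(a), $X$ is continuous on $R$, and $X(\cdot,y)$ is an increasing homeomorphism of $I$ which is the identity outside $\bigcup_{|u|=N}I_u$. The corresponding statements hold for $Y$. Differentials along horizontal or vertical segments are understood below as Stieltjes measures.

\subsubsection{The transverse derivatives}

If $y$ has depth $\ell$, then only $\chi_{\ell-1}$ and $\chi_\ell$ contribute to $X$, and $|\chi_\ell'|\le C\lambda^\ell$. Here and in the next display, $C$ does not depend on $N$. By Lemma \ref{lem1}(a) and the choice of $B$,
\[
|\partial_yX|\le C\lambda^\ell(2/3)^{N+B(\ell-1)}\le C'(2/3)^N2^{-\ell},\qquad\partial_yY\ge\tfrac12(\ell+1)^{-2},
\]
where $C'=C(3/2)^B$. Both partial derivatives are jointly continuous on $I\times(J\setminus K^-)$. For $\partial_yY$, this uses that each coefficient \eqref{defc} is independent of its first index once that index is large.

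Set $e=\partial_yX/\partial_yY$ outside $I\times K^-$, and $e=0$ on $I\times K^-$. Then $e$ is continuous on $R$, and $\sup|e|\to0$ as $N\to\infty$. The function $X(x,\cdot)$ is constant on $K^-$, and its derivative tends to zero as $y$ approaches $K^-$. It is therefore of class $C^1$ on $J$, with derivative zero on $K^-$. Defining $e'$ symmetrically, we obtain
\begin{equation}
\label{transverse}
dX=e\,dY\ \text{ on vertical segments},\qquad dY=e'\,dX\ \text{ on horizontal segments}.
\end{equation}
We take $N$ so large that $|e|,|e'|\le1/10$. Outside $L$, the map $\Phi$ is smooth with Jacobian $(1-ee')\,\partial_xX\,\partial_yY$, which gives the last claim of the lemma.

\subsubsection{$\Phi$ is a homeomorphism}

For $z=(x,y)$ and $\tilde z=(\tilde x,\tilde y)$ in $R$, put
\[
\Delta_1=X(\tilde x,y)-X(x,y),\qquad\Delta_2=Y(\tilde x,\tilde y)-Y(\tilde x,y).
\]
We integrate \eqref{transverse} along the path from $z$ through $(\tilde x,y)$ to $\tilde z$. This gives
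\begin{equation}
\label{increment}
\Phi(\tilde z)-\Phi(z)=\begin{pmatrix}1&\bar e\\ \bar e'&1\end{pmatrix}\begin{pmatrix}\Delta_1\\ \Delta_2\end{pmatrix},
\end{equation}
where $\bar e$ and $\bar e'$ are averages of $e$ and $e'$ along the path. The matrix is invertible, and $\Delta_1=\Delta_2=0$ only if $z=\tilde z$. So $\Phi$ is injective.

The function $X$ equals $x$ on the vertical sides of $R$, and $Y$ equals $y$ on the horizontal sides. Hence $\Phi$ is onto $R$, by the Poincar\'e--Miranda theorem. Every $X(\cdot,y)$ preserves each $I_a$, and every $Y(x,\cdot)$ preserves each $J_a$. So $\Phi$ maps each strip onto itself.

\subsubsection{Differentiability}

Fix $a$. For $y\notin K^-$, let $\eta^y=\sum_i\chi_i(y)\eta_i$, which is the measure $dX$ on the horizontal line at height $y$. Since $\chi_{i+1}\circ S_a=\chi_i$, we have $X(T_ax,S_ay)=\sum_i\chi_i(y)X_{i+1}(T_ax)$. By Lemma \ref{lem1}(c),
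\[
d(X\circ A)=\alpha\,dX\quad\text{on horizontal segments in $I_a\times J$},
\]
where
\[
\alpha(x,y)=\sum_i\chi_i(y)\,\frac{d\eta_i}{d\eta^y}(x)\,E_i(x)\quad\text{for $y\notin K^-$},
\]
and $\alpha(x,y)=E_\infty(x)$ for $y\in K^-$. By Lemma \ref{lem1}(b), $\alpha$ is continuous outside $I_a\times K^-$. At depth $\ell$ it is a convex combination of $E_{\ell-1}$ and $E_\ell$. So $\alpha$ is continuous on all of $I_a\times J$, with values in $[3k/4,3\lambda]$.

The same argument for $Y$ and $A^{-1}$ shows that $d(Y\circ A)=\beta^{-1}dY$ on vertical segments in $I_a\times J$, where $\beta$ is continuous with values in $[3k/4,3\lambda]$.

Let $P=\left(\begin{smallmatrix}1&e\\e'&1\end{smallmatrix}\right)$ and $\Delta=(\Delta_1,\Delta_2)$. The map $A$ sends the path used in \eqref{increment} to a path of the same kind. As $\tilde z\to z$ in $I_a\times J$, we therefore have
\begin{align*}
\Phi(\tilde z)-\Phi(z)&=\big(P(z)+o(1)\big)\Delta,\\
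\Phi(A\tilde z)-\Phi(Az)&=\big(P(Az)\diag(\alpha(z),1/\beta(z))+o(1)\big)\Delta .
\end{align*}
Since $\Phi^{-1}$ is continuous, $F|_D$ is differentiable at $\Phi(z)$, with
\[
DF(\Phi(z))=P(Az)\,\diag(\alpha(z),1/\beta(z))\,P(z)^{-1}.
\]
This matrix is invertible and depends continuously on $z$. For large $N$ it is within $\eps$ of the diagonal factor.

\subsubsection{The boundary of $D$}

Since $E_{-1}=\lambda$, and since $X_{-1}$ and $X_0$ fix the endpoints of $I_a$ and $I$, we have $X_0\circ T_a=T_a\circ X_{-1}$ on $I_a$. If $y$ is close to $\partial J$, then $\chi_{-1}(y)=\chi_0(S_ay)=1$. Moreover, $Y(\cdot,y)=y$ and $Y(\cdot,S_ay)=S_ay$. Thus, for $x\in I_a$,
\[
\Phi A(x,y)=(X_0(T_ax),S_ay)=(T_aX_{-1}(x),S_ay)=A\Phi(x,y).
\]
If instead $x\in I_a$ is close to $\partial I_a$, the same conclusion follows from the symmetric identity $Y_{-1}\circ S_a=S_a\circ Y_0$. So $F=A$ near $\partial D$. Since $F$ maps $D$ bijectively onto $D'=A(D)$, it is a $C^1$ diffeomorphism of $\bT^2$. \qed

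\subsection{Proof of Lemma \ref{lem3}}

With $\Omega$ as in \eqref{Omega}, define
\[
\Theta(x,y)=\sum_{i,m\ge-1}\Omega(i+m)\,\chi_i(y)\,\psi_m(x).
\]
By \eqref{equiv} and its counterpart for $\chi_i$, composition with $A$ on $D$ raises one index by one and lowers the other by one. Hence $\Theta\circ A=\Theta$ on $D\setminus L$.

Outside $D'$, only $\chi_{-1}$ and $\chi_0$ can be non-zero, and then \eqref{Omega} says exactly that $\Theta=\partial_xX$. The sequence $\Omega$ depends only on $q$ and $\gamma(0,\cdot)$, so it is the same for the maps $Y_m$. Therefore $\Theta=\partial_yY$ outside $D$.

From now on, constants may depend on $N$, and we write $\langle m\rangle=m+3$. Since $\gamma(0,m)=3/m$ for large $m$, we have
\begin{equation}
\label{Omegabound}
\Omega(n)\le Cq^{-n}\langle n\rangle^{-4}\qquad\text{for $n\ge-2$}.
\end{equation}
As $\int\chi_i\int\psi_m\le Cq^{i+m}$, it follows that $\int\Theta\le C\sum_n\langle n\rangle^{-3}<\infty$.

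Suppose finally that all $\mu_n$ are uniform. Then $c(i,u)$ depends only on $i$ and $m=|u|$. We denote it by $c(i,m)$, and put $c(i,-1)=1$. For $i\ge0$, the sums $\sum_{j\le2n_i}\gamma(i,j)$ are bounded independently of $i$. By \eqref{defc},
\[
q^mc(i,m)\ge C^{-1}\langle m\rangle^{-2}\ \text{ if }m\le2n_i,\qquad q^mc(i,m)\ge C^{-1}m^{-1}(n_i/m)^3\ \text{ if }m>2n_i .
\]
Together with \eqref{Omega}, this shows that for all $i,m\ge-1$,
\[
c(i,m)\ge C^{-1}q^{-m}\langle m\rangle^{-2}\min\big\{1,\langle i\rangle/\langle m\rangle\big\}^2 .
\]
The right-hand side changes by a bounded factor when $i$ or $m$ changes by one. So if $x$ has depth $m$ and $y$ has depth $i$, it is also a lower bound for $\partial_xX$, with a different constant. The symmetric bound holds for $\partial_yY$. Multiplying the two, we get
\[
\partial_xX\,\partial_yY\ge C^{-1}q^{-i-m}\max\{\langle i\rangle,\langle m\rangle\}^{-4}.
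\]
By \eqref{Omegabound}, $\Theta/(\partial_xX\,\partial_yY)$ is bounded. \qed

\section{Proof of Theorem \ref{main}}
\label{sec:close}

We apply Proposition \ref{prop} to a high power of $A_0$, and then distribute the perturbation over the intermediate iterates.

Let $n$ be a large prime and $A=A_0^n$. Take the linear horseshoe from Lemma \ref{horseshoe}, for which $q\ge c/n$. Its \emph{floors} $A_0^t(D)$, $0\le t<n$, are pairwise disjoint, and those with $t>0$ do not meet $R$. Let $F$ be given by Proposition \ref{prop}, with uniform $\mu_n$. Below, $o(1)$ refers to the limit $\eps\to0$ with $n$ fixed. The measure
\[
\sigma_1=\sigma+\Leb|_\Lambda
\]
is $F$-invariant. It has a bounded and almost everywhere positive density, and it equals $\Leb$ outside $D\cap D'$.

The map $g=A^{-1}F$ sends each strip $I_a\times J$ to itself, and is the identity near its boundary. Up to $o(1)$, its derivative is a diagonal matrix with entries in $[q/3,3/q]$. For $w\in[0,1]$, let $g_w=(1-w)\id+wg$ on each strip. Every average of $Dg_w$ along a segment is invertible if $\eps$ is small. So $g_w$ is a diffeomorphism of the strip, equal to the identity near the boundary.

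For $d\in[q/3,3/q]$ we have
\[
\Big|\frac{\partial}{\partial w}\log(1-w+wd)\Big|\le\frac1{w+q/3}+\frac1{1-w+q/3}.
\]
The integral of the right-hand side over $[0,1]$ is $O(\log n)$. Choose $0=w_0<\cdots<w_n=1$ dividing this integral into $n$ equal parts. Define
\[
f=A_0^{t+1}\circ g_{w_{t+1}}\circ g_{w_t}^{-1}\circ A_0^{-t}\quad\text{on $A_0^t(D)$},\qquad 0\le t<n,
\]
and $f=A_0$ elsewhere. Then $f$ is a $C^1$ diffeomorphism, and $f^n=F$ on $D$.

Up to $o(1)$, the matrix $Dg_{w_{t+1}}(z)Dg_{w_t}(z)^{-1}$ is diagonal, with entries $1+O((\log n)/n)$. Diagonal matrices commute with $A_0$, and so
\[
\|Df-A_0\|=O\Big(\frac{\log n}{n}\Big)+o(1).
\]
The components of the floors have diameter $O(n^{-1/2})$, so $f$ is also uniformly close to $A_0$. Choosing first $n$ large and then $\eps$ small, we can place $f$ in any prescribed $C^1$ neighbourhood of $A_0$. In particular, $f$ can be taken to be Anosov.

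Let $\nu=f^t_*(\sigma_1|_D)$ on the floor $A_0^t(D)$, for $0\le t<n$, and let $\nu=\Leb$ elsewhere. Note that $\nu=\sigma_1$ on $R$. The map $f$ sends $\nu$ on each floor to $\nu$ on the next one, and it sends $\nu$ on the last floor to $F_*(\sigma_1|_D)=\nu|_{D'}$. On the complement of the floors we have $f=A_0$, and $\nu$ equals $\Leb$ both on this complement and on its image. Hence $\nu$ is $f$-invariant. Its density is bounded and almost everywhere positive, since only finitely many iterates of $f$ are involved.

Finally, $\bigcup_{0\le t<n}f^t(\Lambda)$ is compact, invariant and totally disconnected. It has positive area, and so does its complement, which is open and non-empty. \qed

\appendix

\section{On the existence of linear horseshoes}

\begin{lemma}
\label{horseshoe}
Let $A_0$ be a hyperbolic automorphism of $\bT^2$ with positive eigenvalues. There is $c>0$ such that for every large prime $n$, the automorphism $A=A_0^n$ has a linear horseshoe with $k\ge c\lambda/n$ strips, where $\lambda$ is the expanding eigenvalue of $A$. Moreover, $R$ is a square of side $O(n^{-1/2})$, and $A_0^t(D)\cap R=\emptyset$ for $0<t<n$.
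\end{lemma}

\begin{proof}
We measure distances in the maximum norm of the coordinates $(x,y)$. All constants depend only on $A_0$. The fixed points of $A$ form a finite group $\Gamma$ of order $\lambda-2+1/\lambda$.

The product $xy$ is a multiple of an integral quadratic form without non-trivial integer zeros. Hence $|xy|\ge c_1$ for all non-zero integer vectors. If a non-zero vector $v=(x,y)$ projects to $\Gamma$, then $Av-v$ is a non-zero integer vector, and so $|xy|\ge c_1/\lambda$. Thus the points of $\Gamma$ are separated by at least $(c_1/\lambda)^{1/2}$. Consequently, a ball of radius $r\ge\lambda^{-1/2}$ contains $O(r^2\lambda)$ of them.

For $0<t<n$, the map $p\mapsto A_0^tp-p$ is an endomorphism of $\Gamma$. Since $n$ is prime, its kernel is the finite set of fixed points of $A_0$. Let $\rho=c_2n^{-1/2}$, and call $p\in\Gamma$ \emph{good} if $A_0^tp$ is at distance more than $5\rho$ from $p$ for all $0<t<n$. The number of points which are not good is $O(n\rho^2\lambda)$. This is at most $|\Gamma|/2$ if $c_2$ is small. By averaging, some square of side $\rho$ contains at least $\rho^2|\Gamma|/2\ge c\lambda/n$ good points. Let $R=I\times J$ be the concentric square of side $2\rho$.

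For each of these good points $p=(x_p,y_p)$, let
\[
T_px=x_p+\lambda(x-x_p),\qquad S_py=y_p+(y-y_p)/\lambda,
\]
and put $I_p=T_p^{-1}(I)$ and $J_p=S_p(J)$. These intervals lie in the interiors of $I$ and $J$, and $A=(T_p,S_p)$ on $I_p\times J$. If two of the strips $I_p\times J$ met, the corresponding affine maps would agree at one point. They would then agree everywhere, and so have the same fixed point. Hence the intervals $I_p$ are disjoint, and so are the intervals $J_p$, because $A$ is injective.

Finally, for $0<t<n$, the rectangle $A_0^t(I_p\times J)$ contains $A_0^tp$ and has sides at most $2\rho$. Since $p$ is good, it does not meet $R$.
\end{proof}

\end{document}
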